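\documentclass{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\TO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\est}{\mathit{est}}
\newcommand{\ball}{\mathit{ball}}
\newcommand{\pos}{\mathit{pos}}

\title{Decremental Near-Additive Shortest Paths in Near-Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dory, Forster, Nazari and de Vos (ICALP 2024) and Koveshi, Roditty and Sapir (2026) maintain near-additive distances between all pairs of an undirected graph under edge deletions. For a total update time of $n^{2+1/k+o(1)}$, their estimates have multiplicative error $1+\eps$ and additive error $O(k)$. In a weighted graph, the additive error is measured in units of the heaviest edge on the shortest path. We reduce the additive error exponentially, to $O(\log k)$, with total update time\footnote{Throughout, $\eps$ is a constant. $\TO(\cdot)$ hides a power of $\log n$ whose exponent may depend on $\eps$.} $\TO(n^{2+1/k})$ and constant query time. The choice $k=\log n$ gives additive error $O(\log\log n)$ in $\TO(n^2)$ total time, which is nearly the size of one distance matrix. The algorithm is combinatorial, handles weighted graphs, and is randomized against an oblivious adversary. We also show that, under the combinatorial clique hypothesis, every combinatorial algorithm needs additive error $\Omega(\log k)$ for constant $k$.
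\end{abstract}

\section{Introduction}

Consider an undirected graph $G$ with $n$ vertices, $m$ initial edges, and positive integer weights bounded by a polynomial in $n$. In the \emph{decremental} all-pairs shortest paths (APSP) problem, edges are deleted or made heavier one at a time, and we must answer distance queries between the updates. The cost of an algorithm is its \emph{total update time} over the whole sequence, including preprocessing. We are interested in algorithms with constant query time.

Bernstein \cite{Ber16} maintains all distances within a factor $1+\eps$ in $\TO(mn)$ total time. This is cubic in dense graphs. Any factor below $2$ allows one to multiply Boolean matrices \cite{DHZ00}, so faster algorithms that keep the factor $1+\eps$ also permit an additive error. Write $|st|$ for the current distance between $s$ and $t$. Write $W_{st}$ for the weight of the heaviest edge on a shortest $st$ path, choosing the path that minimizes this weight. We call an algorithm \emph{$(\alpha,\beta)$-approximate} if its estimates always satisfy
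\[
|st|\ \le\ \est(s,t)\ \le\ \alpha\,|st|+\beta\,W_{st}.
\]
In an unweighted graph the last term is just $\beta$. The approximation is \emph{near-additive} if $\alpha=1+\eps$. Such estimates are almost exact unless the path is only a few times longer than its heaviest edge.

\begin{obs}\label{obs:far}
A $(1+\eps,\beta)$-approximate estimate is within a factor $1+2\eps$ of $|st|$ whenever $|st|\ge \beta W_{st}/\eps$.
\end{obs}

The first decremental results of this kind were for unweighted graphs. Henzinger, Krinninger and Nanongkai \cite{HKN16}, and independently Abraham and Chechik \cite{AC13}, obtained $\beta=2$ in $n^{5/2+o(1)}$ total time. Henzinger, Krinninger and Nanongkai \cite{HKN14} brought the exponent down to $2+1/k$, with $\beta$ exponential in $k$. Dory, Forster, Nazari and de Vos \cite{DFNV24} made $\beta$ linear in $k$. They obtained $\beta=2(k-1)$ in $n^{2+o(1)}(m/n)^{1/k}$ total time.

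Very recently, Koveshi, Roditty and Sapir \cite{KRS26} achieved the same $\beta$ in $n^{2+\frac1{3k-4}+o(1)}$ total time. They also gave the first near-additive algorithms for weighted graphs, including $\beta=2(k-1)$ in $n^{2+\frac{2}{3k-2}+o(1)}$ total time. Table~\ref{tab:results} lists these bounds.

\begin{table}[h]
\centering
\begin{tabular}{l|l|l|l}
\toprule
Total update time & $\beta$ & Graphs & Reference\\
\midrule
$\TO(mn)$ & $0$ & weighted & \cite{Ber16}\\
$n^{5/2+o(1)}$ & $2$ & unweighted & \cite{HKN16,AC13}\\
$\TO(n^{7/3})$ & $2$ & unweighted & \cite{KRS26}\\
$\TO(n^{2+1/k}(37/\eps)^{k-1})$ & $2(1+2/\eps)^{k-2}$ & unweighted & \cite{HKN14}\\
$n^{2+o(1)}(m/n)^{1/k}$ & $2(k-1)$ & unweighted & \cite{DFNV24}\\
$n^{2+1/(3k-4)+o(1)}$ & $2(k-1)$ & unweighted & \cite{KRS26}\\
$n^{2+o(1)}(m/n)^{1/k}$ & $2(k-1)$ & weighted & \cite{KRS26}\\
$n^{2+2/(3k-2)+o(1)}$ & $2(k-1)$ & weighted & \cite{KRS26}\\
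\midrule
$\TO(n^{2+1/k})$ & $O(\eps^{-1}\log k)$ & weighted & Theorem~\ref{thm:main}\\
$\TO(n^{2})$ & $O(\eps^{-1}\log\log n)$ & weighted & Theorem~\ref{thm:main}, $k=\log n$\\
$n^{2+o(1)}(m/n)^{1/k}$ & $O(\eps^{-1}\log k)$ & weighted & Theorem~\ref{thm:sparse}\\
\bottomrule
\end{tabular}
\caption{Decremental $(1+\eps,\beta)$-approximate APSP. Earlier bounds are stated for constant $k$.}
\label{tab:results}
\end{table}

The algorithms of \cite{DFNV24,KRS26} follow the static tradeoff of Dor, Halperin and Zwick \cite{DHZ00}. To halve the excess of the exponent over $2$, they must roughly double $\beta$, and none of them runs in $\TO(n^2)$ time. Koveshi, Roditty and Sapir \cite[Question 1]{KRS26} ask which additive guarantees can be maintained in weighted graphs, and in what total time. We study the near-quadratic end of this question.

\begin{quote}\itshape
What is the smallest $\beta$ for which $(1+\eps,\beta)$-approximate APSP can be maintained in $\TO(n^{2+1/k})$ total time? Is there a near-additive algorithm with total time $\TO(n^2)$?
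\end{quote}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $0<\eps\le1$ be a constant and let $2\le k\le\log n$. There is a randomized combinatorial algorithm that maintains $(1+\eps,O(\eps^{-1}\log k))$-approximate APSP in a weighted undirected graph under edge deletions and weight increases. Its query time is $O(1)$. Against an oblivious adversary, its expected total update time is $\TO(n^{2+1/k})$, plus $O(1)$ for reading each update.
\end{theorem}

So an \emph{additive} increase of $O(1/\eps)$ in $\beta$ now halves the excess in the exponent. For $k=\log n$ we maintain the whole matrix of estimates explicitly, with $\beta=O(\log\log n)$, in $\TO(n^2)$ total time. The estimates are always correct, and only the running time depends on the random choices. For small $k$, the bounds of \cite{DFNV24,KRS26} remain better, since their $\beta$ has small constants and does not depend on $\eps$.

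The logarithmic dependence on $k$ is the right one for combinatorial algorithms. The \emph{combinatorial clique hypothesis} (see \cite{ABV15}) states that for no constants $K\ge3$ and $\eta>0$ does a combinatorial algorithm, even a randomized one, detect a $K$-clique in an $N$-vertex graph in $O(N^{K-\eta})$ time. As usual, ``combinatorial'' is an informal term that excludes fast matrix multiplication.

\begin{theorem}\label{thm:lower}
Assume the combinatorial clique hypothesis. Let $r\ge1$ be an integer constant, let $2r\alpha+\beta<4r$, and let $\eta>0$. No combinatorial algorithm computes $(\alpha,\beta)$-approximate APSP in static unweighted graphs in $O(n^{2+\frac{2}{3^r-1}-\eta})$ time. In particular, for constant $k$ and $\alpha\le 3/2$, time $\TO(n^{2+1/k})$ requires $\beta\ge\log_3(2k+1)-1$.
\end{theorem}

Under this hypothesis, the answer to the first question for combinatorial algorithms is therefore $\beta=\Theta(\log k)$, for every fixed $\eps\le1/2$. The lower bound concerns constant $k$. It does not determine the dependence on $\eps$, and it does not apply to algebraic algorithms.

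\subsection{Other related results}

\begin{enumerate}
\item Static APSP in near-quadratic time

In unweighted graphs, $\TO(n^2)$ time suffices for a $(1,O(\log n))$-approximation \cite{DHZ00} and for a $(2,1)$-approximation \cite{BK07}. Fast matrix multiplication improves the exponents of \cite{DHZ00} for constant additive errors \cite{SY24,JKSV25}. Gupta \cite{Gup25} gave a combinatorial $2$-approximation for pairs at distance $\Omega(\log k)$ in $\TO(n^{2+1/k})$ time. Later algorithms for the factor $2$ use fast matrix multiplication to handle closer pairs \cite{GS26,SS26}. By Observation~\ref{obs:far}, the static case of Theorem~\ref{thm:main} replaces the factor $2$ of \cite{Gup25} by any constant greater than $1$.

\item Techniques that we use

Reusing the estimates of a sparser sample of sources is the method of \cite{DHZ00}. Doubly exponential sampling rates appear in the emulators of Thorup and Zwick \cite{TZ06}. Gupta \cite{Gup25} used them for APSP with a constant additive loss per level, and our induction has the same form. Our geometric sequence of radii is standard for near-additive spanners and hopsets \cite{EP04,TZ06,HKN18}. We also use monotone Even--Shiloach trees \cite{ES81,HKN16}, and the random choice of parents that keeps such trees stable \cite{BKS12,FG19}. The lower bound uses layered graphs of tuples, in the manner of the diameter lower bounds of Backurs, Roditty, Segal, Vassilevska Williams and Wein \cite{BRSVW18}.
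\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

All distances refer to the current graph, and they never decrease. For a vertex set $A$, let $|vA|=\min_{a\in A}|va|$, which is $\infty$ if $A$ is empty. Let $\ball(v,\rho)=\{u:|vu|\le\rho\}$. The adversary is oblivious, so the update sequence is fixed in advance. Logarithms are to base $2$ unless marked. We assume $\eps\le1/2$ and put $Q=n^{1/k}$, so that $2\le Q\le\sqrt n$.

The lemmas in this section use standard arguments, and their proofs are in the appendix. The first one lets us work with graphs of the following kind.

\begin{assumption}\label{ass:unit}
All edge weights lie in $[n^{-O(1)},1]$, and each edge is updated $O(\log n)$ times.
\end{assumption}

\begin{lemma}[Scaling]\label{lem:scale}
Let $\beta\ge1$ and $\Lambda=3\beta/\eps$. Suppose that under Assumption~\ref{ass:unit} we can explicitly maintain, in expected total time $T$, estimates $\est(s,t)\ge|st|$ such that $\est(s,t)\le(1+2\eps)|st|+\beta$ whenever the right side is at most $\Lambda$. Then we can maintain $(1+7\eps,4\beta)$-approximate APSP in general graphs, with constant query time, in expected total time $\TO(T)$ plus $O(1)$ per update.
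\end{lemma}

Assumption~\ref{ass:unit} is in force from here to the end of Section~\ref{sec:sparse}. Theorem~\ref{thm:main} uses one result as a black box.

\begin{theorem}[Bernstein \cite{Ber17}]\label{thm:sssp}
Consider an undirected graph with $b\le n$ vertices and weight ratio $n^{O(1)}$, undergoing edge deletions and weight increases. A deterministic algorithm maintains $(1+\eps)$-approximate distances from a fixed source to all vertices in $\TO(b^2)$ total time, plus $O(1)$ per update.
\end{theorem}

These estimates are stored explicitly. We run the algorithm with $\eps/3$, keep the largest value that each estimate has had, and round it up to a power of $1+\eps/3$. We may thus assume that every estimate is non-decreasing and changes $O(\log n)$ times.

\begin{definition}[Sampling]\label{def:sample}
Let $d_0=1$ and
\[
d_{j+1}=\min\bigl\{Qd_j^2,\ \sqrt{nd_j}\bigr\},
\]
stopping at the first index $\ell$ with $d_\ell\ge n/Q$. For $0\le j\le\ell$, the set $A_j$ contains each vertex independently with probability $1/d_j$. In particular $A_0=V$. Finally, put $d_{\ell+1}=n$ and $A_{\ell+1}=\emptyset$.
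\end{definition}

The sequence $d_j$ is increasing. For every $0\le j\le \ell$ it satisfies
\begin{equation}\label{eq:rates}
d_{j+1}\le Qd_j^2\qquad\text{and}\qquad d_{j+1}^2\le Qnd_j.
\end{equation}

\begin{lemma}\label{lem:sample}
We have $1\le\ell\le2\log k+2$. For any constant $c$, the following hold with probability at least $1-n^{-c}$ for all $j$. First, $|A_j|=\TO(n/d_j)$. Second, at all times and for all $v$ and $\rho$, if $|vA_j|>\rho$ then $\ball(v,\rho)$ has $\TO(d_j)$ vertices.
\end{lemma}

We use these two properties only to bound running times. The algorithm takes polynomial time in any case, so we fix the sets $A_j$ and assume that both properties hold.

For $1\le j\le\ell$, contract $A_j$ to a single source and apply Theorem~\ref{thm:sssp}. In $\TO(n^2)$ total time this gives non-decreasing values $p_j(v)$ with
\begin{equation}\label{eq:p}
|vA_j|\le p_j(v)\le 2|vA_j|.
\end{equation}
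We put $p_0(v)=0$ and $p_{\ell+1}(v)=\infty$.

\subsection{New Notations}

We use the following parameters:
\[
R=\frac{200}{\eps},\qquad
\beta_i=40R(\ell-i),\qquad
\Lambda=\frac{3\beta_0}{\eps},\qquad
r_j=\Bigl(\frac{\eps}{100}\Bigr)^{\ell+1-j},\qquad
\mu=r_0.
\]
Thus $\mu=r_0<r_1<\dots<r_{\ell+1}=1$. Since $\ell=O(\log\log n)$, we have $\Lambda/\mu=(\log n)^{O(\log(1/\eps))}=\TO(1)$.

\begin{definition}[Stars]
For $0\le j\le \ell$, each $c\in A_j$ is the center of two $j$-stars: a \emph{short} one of radius $r_{j+1}/8$ and a \emph{long} one of radius $R$. The $j$-star $\sigma$ with center $c$ and radius $\rho$ is \emph{created} when $p_{j+1}(c)>2\rho$ first holds. Its vertex set $B_\sigma$ is $\ball(c,\rho)$ at that moment, and this set never changes. From then on we run Theorem~\ref{thm:sssp} from $c$ in the induced graph $G[B_\sigma]$. We denote the estimate for $y\in B_\sigma$ by $\delta_\sigma(y)$.
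\end{definition}

\begin{lemma}\label{lem:stars}
Let $\sigma$ be a created star with center $c$ and radius $\rho$. Then $\delta_\sigma(y)\ge|cy|$ for all $y\in B_\sigma$. Any vertex $y$ with $|cy|\le\rho$ lies in $B_\sigma$ and has $\delta_\sigma(y)\le(1+\eps)|cy|$. The $j$-stars have total size $\TO(Qnd_j)$, and all stars can be maintained in $\TO(Qn^2)$ total time.
\end{lemma}

Our estimates will be labels in auxiliary directed graphs. We say \emph{vertices} and \emph{edges} for $G$, and \emph{nodes} and \emph{arcs} for these graphs.

\begin{definition}[Networks]
A \emph{network} is a directed graph with a fixed set of \emph{roots}. Each node $x$ has a position $\pos(x)\in V$. The weight of an arc is a positive multiple of $\mu$, and is at least the distance in $G$ between the positions of its ends. After each update of $G$, the network receives one batch of changes, which may add nodes, insert arcs, delete arcs and increase weights.

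Some non-root nodes are designated as \emph{relays}. A relay receives no new incoming arc after the batch that adds it, and no cycle consists only of relays. A \emph{route} is a path of one or more arcs whose inner nodes are relays and whose ends are not.
\end{definition}

An arc \emph{of length} $w$ is given as its weight the smallest multiple of $\mu$ greater than $w$. This weight is at most $w+\mu$. An arc whose length becomes infinite is deleted.

The next lemma is the monotone Even--Shiloach tree, in the form that we need.

\begin{lemma}[Labels]\label{lem:labels}
In a network we can maintain non-decreasing labels $\lambda(x)$, each a multiple of $\mu$ in $[0,\Lambda]$ or $\infty$. Roots have label $0$. The total time is $\TO(1)$ times the number of nodes, arcs and arc changes that ever occur. After each batch the following hold.
\begin{enumerate}[label=(L\arabic*),noitemsep]
\item\label{L1} Each non-root $x$ with a finite label has a \emph{tight} arc, that is, an arc $y\to x$ of weight $w$ with $\lambda(y)+w\le\lambda(x)$. Moreover, $\lambda(x)$ is at least the distance in $G$ from $\pos(x)$ to the positions of the roots.
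\item\label{L2} Let $\Phi\ge0$ be a function on the non-relay nodes that never decreases over time. Suppose that after every batch, each non-relay, non-root node $x$ with $\Phi(x)\le\Lambda$ is \emph{supported}: there is a route of some weight $w$ from some node $y$ to $x$ with $\Phi(y)+w\le\Phi(x)$. Then $\lambda(x)\le\Phi(x)$ whenever $\Phi(x)\le\Lambda$.
\end{enumerate}
\end{lemma}

The potential $\Phi$ appears only in the analysis.

\section{Overview}\label{sec:overview}

We first explain why $O(\log k)$ levels suffice, under an assumption that we make in this section only.

\begin{assumption}\label{ass:static}
The graph is unweighted and there are no updates.
\end{assumption}

We process the sources in $A_\ell,A_{\ell-1},\dots,A_0$ in this order. The set $A_\ell$ has $\TO(Q)$ vertices, so we can search the whole graph from each of them. Suppose that we have estimates from $A_{i+1}$ to all vertices, and consider a source $a\in A_i$. We can afford to search a graph with $\TO(Qnd_i)$ edges from $a$. Take a target $v$ and try to move from $v$ towards $a$. There are three cases.

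\begin{enumerate}
\item \emph{Some $c\in A_{i+1}$ is within distance $R+1$ of $v$.} We already have an estimate between $c$ and $a$, so we go to $c$ and finish. This adds $O(R)$ to the additive error, and it happens only once.

\item \emph{Case 1 fails, and some $c\in A_i$ is within distance $1$ of $v$.} Then $|cA_{i+1}|>R$, so $\ball(c,R)$ has $\TO(d_{i+1})$ vertices. We join $c$ to all of them. Over all such $c$, this takes $\TO(nd_{i+1}/d_i)=\TO(Qnd_i)$ edges. Going through $c$, we either reach $a$ or advance $R-1$ steps along the shortest path. The detour costs at most $2$, which is less than an $\eps$ fraction of $R-1$.

\item \emph{No vertex of $A_i$ is within distance $1$ of $v$.} Then $v$ has degree $\TO(d_i)$. We keep all its edges and advance one step with no error.
\end{enumerate}

The algorithm of \cite{DHZ00} keeps all edges at vertices of degree up to $d_{i+1}$, which forces $d_{i+1}\le Qd_i$. Case 2 allows $d_{i+1}=Qd_i^2$ instead. The other constraint in Definition~\ref{def:sample} lets us spend quadratic time on each ball. Both constraints together leave $O(\log k)$ levels. The radius $R$ is the same at every level, so the additive errors sum to $O(R\log k)$.

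Removing Assumption~\ref{ass:static} raises three difficulties.

\begin{itemize}
\item A vertex passes from one case to the next as edges disappear, so the search graph of $a$ gains edges. We therefore prove bounds that depend on current distances and not on a particular path. Such bounds never decrease, and \ref{L2} applies to them.

\item A weighted path may have very many light edges, and we cannot round each of them to a multiple of $\mu$. Short stars let us cross many light edges with only three arcs.

\item In Case 1, the vertex $c$ may change often, and each change would have to be passed to every source in $A_i$. We do not store $c$ at all. We maintain a forest rooted at $A_{i+1}$ whose arcs change $\TO(n)$ times in total, and each source gets a copy of it. A single change may give many nodes a new root, but a node causes work only when its label rises.
\end{itemize}

\section{Organisation of the paper}

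Section~\ref{sec:forest} constructs the forest. Section~\ref{sec:main} states the inductive claim, derives Theorem~\ref{thm:main} from it, and proves the base case. Section~\ref{sec:general} contains the inductive step. Section~\ref{sec:sparse} gives a bound that improves with the sparsity of the graph, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Maintaining a stable forest}\label{sec:forest}

This section proves the following lemma.

\begin{lemma}\label{lem:forest}
Let $1\le i\le\ell$. In $\TO(Qn^2)$ expected total time we can maintain a network $F_i$ with $\TO(n)$ nodes, together with non-decreasing labels $\pi_i$. Every vertex of $G$ is a node of $F_i$ positioned at itself, and the roots are $A_i$ and have label $0$. The following hold.
\begin{enumerate}[label=(F\arabic*),noitemsep]
\item\label{F1} For every vertex $v$, $\pi_i(v)\le(1+2\eps)|vA_i|+1$ whenever the right side is at most $\Lambda$.
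\item\label{F2} Every non-root $x$ with a finite label has one designated tight arc, its \emph{parent arc}.
\item\label{F3} The parent arcs and their weights change $\TO(n)$ times in total, in expectation.
\end{enumerate}
\end{lemma}

\subsection{Part 1: Crossing light edges}

For each vertex $y$, we introduce a node $y^\circ$ with position $y$. Each created short star $\sigma$ is also a node, positioned at its center. These nodes will be relays. We consider three types of arcs.
\begin{enumerate}[label=(T\arabic*),noitemsep]
\item\label{T1} An arc $y\to y^\circ$ of length $0$, and for each edge $(z,y)$ of $G$, an arc $z\to y^\circ$ whose length is the weight of that edge.
\item\label{T2} An arc $y^\circ\to\sigma$ of length $\delta_\sigma(y)$, for each $y\in B_\sigma$.
\item\label{T3} An arc $\sigma\to v$ of length $\delta_\sigma(v)$, for each $v\in B_\sigma$.
\end{enumerate}

The \emph{level} of a vertex $v$ is the least $j\ge0$ with $p_{j+1}(v)>r_{j+1}$. It is at most $\ell$. If $v$ has level $j$, then $|vA_j|\le p_j(v)\le r_j$.

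\begin{lemma}\label{lem:exists}
Suppose that $p_{j+1}(v)>r_{j+1}$, and that $c\in A_j$ satisfies $|vc|\le r_j$. Then the short $j$-star of $c$ has been created and contains $v$.
\end{lemma}

\begin{proof}
By \eqref{eq:p}, $|vA_{j+1}|>r_{j+1}/2$. Hence $p_{j+1}(c)\ge|cA_{j+1}|>r_{j+1}/2-r_j\ge r_{j+1}/4$, which is twice the radius of the star. The star contains $v$ by Lemma~\ref{lem:stars}, because $r_j\le r_{j+1}/8$.
\end{proof}

\begin{lemma}\label{lem:move}
Let $|va|<\infty$, and let $j$ be the level of $v$. Let $c$ be a vertex of $A_j$ nearest to $v$, and let $\sigma$ be its short $j$-star. There are vertices $y,z$ on a shortest $va$ path, with $|cy|\le1$, such that
\[
z\to y^\circ\to\sigma\to v
\]
consists of arcs of types \ref{T1}--\ref{T3}, and its weight $w$ satisfies one of the following:
\begin{enumerate}[label=(\alph*),noitemsep]
\item $z=a$ and $w\le(1+\eps)|va|+1$;
\item $w\le(1+2\eps)|vz|$.
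\end{enumerate}
\end{lemma}

\begin{proof}
The star $\sigma$ exists and contains $v$ by Lemma~\ref{lem:exists}. Follow a shortest path from $v$ to $a$, and let $y$ be its last vertex with $|vy|\le r_{j+1}/16$. If $y=a$, put $z=a$. Otherwise let $z$ be the vertex after $y$.

We have $|cy|\le r_j+|vy|\le r_{j+1}/8$. So Lemma~\ref{lem:stars} applies to both $v$ and $y$, and
\[
w\ \le\ |zy|+(1+\eps)(r_j+|vy|)+(1+\eps)r_j+3\mu\ \le\ (1+\eps)|vz|+6r_j.
\]
If $y=a$, this gives (a), since $6r_j\le1$. Otherwise $|vz|>r_{j+1}/16$. Then $6r_j=6\eps r_{j+1}/100\le\eps|vz|$, which gives (b).
\end{proof}

\subsection{Part 2: The network $F_i$ and its labels}

The network $F_i$ contains all vertices, all nodes $y^\circ$, and all arcs of type \ref{T1}. When a short star is created, we add its node and its arcs of type \ref{T2}.

The arcs of type \ref{T3} that enter a vertex $v$ are inserted in at most $\ell+1$ groups. For each $j$, consider the update after which $p_{j+1}(v)>r_{j+1}$ first holds. Once the stars due at this update have been created, we insert $\sigma\to v$ for every existing short $j$-star $\sigma$ that contains $v$. Here and below, initialization counts as an update.

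The route of Lemma~\ref{lem:move} is always present in $F_i$. Only its last arc needs an argument. When $p_{j+1}(v)>r_{j+1}$ first held, the distance $|vc|$ was no larger than it is now, so it was at most $r_j$. By Lemma~\ref{lem:exists}, the star $\sigma$ existed then and contained $v$. So the arc was inserted. It has not been deleted, since $\delta_\sigma(v)$ is still finite.

Let $\pi_i$ be the labels that Lemma~\ref{lem:labels} maintains in $F_i$. To prove \ref{F1}, put $\Phi(v)=0$ for $v\in A_i$, and $\Phi(v)=(1+2\eps)|vA_i|+1$ for the other vertices. Let $v\notin A_i$ have $\Phi(v)\le\Lambda$, and apply Lemma~\ref{lem:move} with a vertex $a\in A_i$ nearest to $v$. In case (a), $\Phi(a)+w\le\Phi(v)$. In case (b),
\[
\Phi(z)+w\ \le\ (1+2\eps)(|za|+|vz|)+1\ =\ \Phi(v).
\]
So $v$ is supported, and \ref{F1} follows from \ref{L2}.

\subsection{Part 3: Choosing parents}

Each arc of $F_i$ receives an independent random priority when it is inserted. After each batch, the parent arc of a non-root node with a finite label is its tight arc of least priority. By \ref{L1}, this gives \ref{F2}. The arcs, weights and labels of $F_i$ do not depend on the priorities.

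Fix a node $x$. Start a new \emph{phase} of $x$ at each batch in which its label rises or it receives new incoming arcs. There are $O(\Lambda/\mu+\ell)=\TO(1)$ phases. Within a phase, the set of tight arcs entering $x$ can only shrink, because labels and weights never decrease.

List the tight arcs at the start of a phase so that those that stay tight longer come first. Whenever the $t$-th arc is tight, so are all earlier ones. It can therefore become the parent arc only if it has the least priority among the first $t$ arcs, which happens with probability $1/t$. So $x$ has $O(\log n)$ parent arcs in a phase, in expectation. A tight arc has weight at most $\Lambda$, so the weight of each parent arc changes at most $\Lambda/\mu$ times.

\subsection{Proof of Lemma~\ref{lem:forest}}

The network has at most $2n+\sum_j|A_j|=\TO(n)$ nodes. Summing the bound of Part 3 over them gives \ref{F3}. By Lemma~\ref{lem:stars}, the network ever contains $\TO(Qn^2)$ arcs, and each changes its weight $O(\log n)$ times. So the labels cost $\TO(Qn^2)$ time.

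To find parents, each node keeps its tight incoming arcs in a heap ordered by priority, and rebuilds the heap in each phase. We test an arc again whenever its weight or the label of its tail rises. This takes $\TO(1)$ time per arc in total. \qed

\section{Our Main Algorithm}\label{sec:main}

For each $i$ from $\ell$ down to $0$, we maintain estimates from the sources in $A_i$ to all vertices.

\begin{lemma}\label{lem:main}
In $\TO(Qn^2)$ expected total time we can explicitly maintain non-decreasing estimates $\est_i(a,v)$, for all $0\le i\le\ell$, $a\in A_i$ and $v\in V$. Each estimate changes $\TO(1)$ times. It satisfies $\est_i(a,v)\ge|av|$, and
\begin{equation}\label{eq:goal}
\est_i(a,v)\le(1+2\eps)|av|+\beta_i\qquad\text{whenever the right side is at most }\Lambda.
\end{equation}
\end{lemma}

This lemma implies Theorem~\ref{thm:main}. Since $A_0=V$, the estimates $\est_0$ meet the hypothesis of Lemma~\ref{lem:scale} with $\beta=\beta_0=40R\ell=O(\eps^{-1}\log k)$. We obtain a $(1+7\eps,4\beta_0)$-approximation in $\TO(n^{2+1/k})$ expected total time, and it remains to replace $\eps$ by $\eps/7$.

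An update is processed in the following order. We first update the values $p_j$, then the stars, and then the networks $F_j$. Finally we update $\est_\ell,\est_{\ell-1},\dots,\est_0$. Each structure thus receives its whole batch of changes before it adjusts its own labels. We prove Lemma~\ref{lem:main} by downward induction on $i$.

\subsection{Our Algorithm: The base case}

For $i=\ell$, run Theorem~\ref{thm:sssp} on $G$ from every $a\in A_\ell$. The estimates satisfy \eqref{eq:goal} with $\beta_\ell=0$. Since $|A_\ell|=\TO(n/d_\ell)=\TO(Q)$, the total time is $\TO(Qn^2)$.

\section{Our Algorithm: The General Case}\label{sec:general}

Let $i<\ell$, and suppose that $\est_{i+1}$ is maintained as claimed. For each source $a\in A_i$, we maintain a network $N_a$. Every vertex of $G$ is a node of $N_a$ positioned at itself, and $a$ is the only root. We define $\est_i(a,v)$ to be the label of $v$ in $N_a$. This label is non-decreasing and changes $\TO(1)$ times. It is at least $|av|$ by \ref{L1}.

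For the upper bound we use the potential
\[
\Phi(a)=0,\qquad\qquad \Phi(v)=(1+2\eps)|av|+\beta_i\quad\text{for }v\ne a.
\]
By \ref{L2}, it suffices to show that the nodes of $N_a$ are supported. The network has three parts, one for each case of the overview. Throughout, $v\ne a$ is a vertex with $\Phi(v)\le\Lambda$.

\subsection{Part 1: Vertices with $p_{i+1}(v)\le6R$}

For each node $x$ of $F_{i+1}$, the network $N_a$ has a \emph{copy} $\hat x$ with the same position. Copies are not relays. We add the following arcs.
\begin{enumerate}[noitemsep]
\item An arc $a\to\hat c$ of length $\est_{i+1}(c,a)$, for each $c\in A_{i+1}$.
\item An arc $\hat y\to\hat x$ for each current parent arc $y\to x$ of $F_{i+1}$, with the same weight.
\item An arc $\hat u\to u$ of length $0$, for each vertex $u$.
\end{enumerate}
We extend the potential to copies by
\[
\Phi(\hat x)=(1+2\eps)\,|a\,\pos(x)|+\beta_{i+1}+1+3\pi_{i+1}(x).
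\]
This value never decreases, even when $x$ moves to a different tree of the forest.

\begin{lemma}\label{lem:part1}
Every copy $\hat x$ with $\Phi(\hat x)\le\Lambda$ is supported. If $p_{i+1}(v)\le6R$, then $v$ is supported.
\end{lemma}

\begin{proof}
Suppose first that $x$ is a root $c\in A_{i+1}$. Then $(1+2\eps)|ac|+\beta_{i+1}\le\Lambda$, so the induction hypothesis applies to $\est_{i+1}(c,a)$. The arc $a\to\hat c$ therefore has weight at most $(1+2\eps)|ac|+\beta_{i+1}+\mu\le\Phi(\hat c)$.

Suppose next that $x$ is not a root. Its label is finite, so it has a parent arc $y\to x$ of some weight $w$. We have $\pi_{i+1}(y)\le\pi_{i+1}(x)-w$ and $|a\,\pos(y)|\le|a\,\pos(x)|+w$. Since $\eps\le1/2$,
\[
\Phi(\hat y)+w\ \le\ \Phi(\hat x)+(1+2\eps)w-3w+w\ \le\ \Phi(\hat x).
\]

Finally, let $p_{i+1}(v)\le6R$. As $12R+1\le\Lambda$, property \ref{F1} gives $\pi_{i+1}(v)\le12R+1$. The arc $\hat v\to v$ has weight $\mu\le1$, and
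\[
\Phi(\hat v)+\mu\ \le\ (1+2\eps)|av|+\beta_{i+1}+36R+5\ \le\ \Phi(v),
\]
because $\beta_i=\beta_{i+1}+40R$.
\end{proof}

\subsection{Part 2: Vertices with $p_{i+1}(v)>6R$ and $p_i(v)\le14$}

When a long $i$-star $\sigma$ is created, we add it to $N_a$ as a relay positioned at its center. For each $y\in B_\sigma$, we add the arcs $y\to\sigma$ and $\sigma\to y$, both of length $\delta_\sigma(y)$.

\begin{lemma}\label{lem:part2}
If $p_{i+1}(v)>6R$ and $p_i(v)\le14$, then $v$ is supported.
\end{lemma}

\begin{proof}
Take $c\in A_i$ with $|vc|\le14$. By \eqref{eq:p}, $p_{i+1}(c)\ge|cA_{i+1}|>3R-14>2R$. So the long $i$-star $\sigma$ of $c$ has been created.

Follow a shortest path from $v$ to $a$, and let $y$ be its last vertex with $|vy|\le R/2$. Both $v$ and $y$ are within distance $R$ of $c$. By Lemma~\ref{lem:stars}, the route $y\to\sigma\to v$ exists and has weight
\[
w\ \le\ (1+\eps)(14+|vy|)+(1+\eps)\,14+2\mu\ \le\ (1+\eps)|vy|+44.
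\]
If $y=a$, then $\Phi(a)+w\le\Phi(v)$, since $\beta_i\ge44$.

Otherwise, the next edge of the path has weight at most $1$, so $|vy|>R/2-1\ge R/4$. Then $\eps|vy|\ge50$, and hence $w\le(1+2\eps)|vy|$. We conclude that
\[
\Phi(y)+w\ \le\ (1+2\eps)(|ay|+|yv|)+\beta_i\ =\ \Phi(v).\qedhere
\]
\end{proof}

\subsection{Part 3: Vertices with $p_i(v)>14$}

Here we use the routes of Lemma~\ref{lem:move}. A source cannot afford all arcs of types \ref{T1}--\ref{T3}, so we include them only far from $A_i$. After each update we do the following, in order.
\begin{enumerate}
\item For each vertex $y$ for which $p_i(y)>2$ holds for the first time, add the relay $y^\circ$ and its arcs of type \ref{T1}.
\item For each $j<i$, consider every created short $j$-star $\sigma$ that is not yet in $N_a$ and whose center $c$ has $p_i(c)>6$. Add the relay $\sigma$ and all its arcs of type \ref{T3}. Also add its arcs of type \ref{T2} from those nodes $y^\circ$ that are present at this moment.
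\end{enumerate}

\begin{lemma}\label{lem:part3}
If $p_i(v)>14$, then $v$ is supported.
\end{lemma}

\begin{proof}
We have $i\ge1$ because $p_0(v)=0$. Since $p_i(v)>r_i$, the level $j$ of $v$ is less than $i$. Take $c$, $\sigma$, $y$ and $z$ from Lemma~\ref{lem:move}. We check that the route $z\to y^\circ\to\sigma\to v$ lies in $N_a$.

By \eqref{eq:p}, $|vA_i|>7$. As $|vc|\le1$, we get $p_i(c)\ge|cA_i|>6$. So $\sigma$ has been added, together with the arc $\sigma\to v$.

Consider the moment at which $\sigma$ was added. At that moment $|cA_i|>3$. Also $|cy|\le1$, since this holds now and distances never decrease. Hence $p_i(y)\ge|yA_i|>2$ held then. So $y^\circ$ was present with its arcs of type \ref{T1}, and the arc $y^\circ\to\sigma$ was added. All three arcs still have finite length, so none has been deleted.

Let $w$ be the weight of the route. In case (a) of Lemma~\ref{lem:move}, $\Phi(a)+w\le(1+\eps)|av|+1\le\Phi(v)$. In case (b), $\Phi(z)+w\le(1+2\eps)(|az|+|zv|)+\beta_i=\Phi(v)$.
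\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}

Lemmas~\ref{lem:part1}--\ref{lem:part3} cover every vertex and every copy. So \ref{L2} gives \eqref{eq:goal}.

For the running time, we count the nodes, arcs and arc changes that ever occur in $N_a$.
\begin{enumerate}
\item Part 1 has $\TO(n)$ nodes. Each arc $a\to\hat c$ changes $\TO(1)$ times, by induction. By \ref{F3}, the copies of parent arcs account for $\TO(n)$ changes in expectation.
\item Part 2 has at most $n$ nodes and, by Lemma~\ref{lem:stars}, $\TO(Qnd_i)$ arcs.
\item Part 3 has $\TO(n)$ nodes. When $y^\circ$ is added, $|yA_i|>1$, and all neighbors of $y$ lie in $\ball(y,1)$. By Lemma~\ref{lem:sample}, $y^\circ$ has $\TO(d_i)$ arcs of type \ref{T1}. The short stars contribute $\sum_{j<i}\TO(Qnd_j)=\TO(Qnd_i)$ arcs.
\end{enumerate}
Each arc in Parts 2 and 3 changes its weight $O(\log n)$ times. Except for the arcs $a\to\hat c$, the changes are the same for all $a\in A_i$. We find them once, while updating the values $p_j$, the stars and $F_{i+1}$, and pass them to each source.

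By Lemma~\ref{lem:labels}, one source costs $\TO(Qnd_i)$ expected time. All sources in $A_i$ together cost
\[
\TO\Bigl(\frac n{d_i}\cdot Qnd_i\Bigr)=\TO(Qn^2).
\]
There are $O(\log k)$ values of $i$. The shared structures cost $\TO(Qn^2)$ by Lemmas~\ref{lem:stars} and~\ref{lem:forest}. This proves Lemma~\ref{lem:main}, and with it Theorem~\ref{thm:main}. \qed

\section{A bound for all densities}\label{sec:sparse}

In a sparse graph we can afford the base case for more sources, so the induction can start at a lower level.

\begin{theorem}\label{thm:sparse}
For $m\ge n$, Theorem~\ref{thm:main} also holds with expected total update time $n^{2+o(1)}(m/n)^{1/k}$.
\end{theorem}

\begin{proof}
Bernstein, Probst Gutenberg and Saranurak \cite{BGS21} explicitly maintain $(1+\eps)$-approximate distances from one source in a decremental undirected graph with polynomial weight ratio. Their algorithm is deterministic and takes $m^{1+o(1)}$ total time. After the rounding in Lemma~\ref{lem:scale}, an edge has $O(\log n)$ possible weights. We represent it by a two-edge path for each of them, which turns weight increases into deletions. As with Theorem~\ref{thm:sssp}, we may assume that the estimates are non-decreasing and change $O(\log n)$ times.

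Let $D=m/n$, and now put $Q=\max\{2,D^{1/k}\}$. Then $Q=n^{1/k'}$ for some $2\le k'\le\log n$. We use Definition~\ref{def:sample} with this $Q$, so that $\ell\le2\log k'+2$. Let $h$ be the least index $h\ge1$ with $d_h\ge D/Q$. We have $h\le\ell$.

We claim that $h=O(\log k)$. For $1\le j<h$ we have $Qd_j<D\le Q^k$. If $d_{j+1}=Qd_j^2$ for all these $j$, then $\log(Qd_j)$ doubles at each of these steps, and $h\le\log k+2$. Otherwise $\sqrt{nd_j}<Qd_j^2$ for one such $j$. Then $n<(Qd_j)^3<Q^{3k}$. Hence $k'<3k$ and $h\le\ell\le2\log(3k)+2$.

Redefine $\beta_i=40R(h-i)$ for $i\le h$, and $\Lambda=3\beta_0/\eps$. We still have $\Lambda\ge12R+1$ and $\Lambda/\mu=\TO(1)$. Maintain $\est_h$ by running the algorithm of \cite{BGS21} from each vertex of $A_h$. This takes $\TO(nQ/D)\cdot m^{1+o(1)}=Qn^{2+o(1)}$ time. Section~\ref{sec:general} applies unchanged to the levels $i<h$ and takes $\TO(Qn^2)$ expected time. Lemma~\ref{lem:scale} completes the proof.
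\end{proof}

\section{A lower bound}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. Let $q=(3^r-1)/2$. We reduce from detecting a clique of size $2q+1=3^r$ in a graph $H$ with $N$ vertices. For $r=1$, this is the familiar reduction from triangle detection.

Split each tuple $z\in V(H)^q$ into consecutive \emph{blocks} $z_0,\dots,z_{r-1}$, where $z_i$ has $3^i$ entries. Write $z_{<i}$ for the blocks before $z_i$, and $z_{\ge i}$ for the others. Then $z_{<i}$ has $(3^i-1)/2$ entries. A sequence of vertices \emph{is a clique} if its entries are distinct and pairwise adjacent in $H$.

The graph $G$ has $2r+1$ layers
\[
L_0,\ L_1,\ \dots,\ L_r=L'_r,\ \dots,\ L'_1,\ L'_0,
\]
each a copy of $V(H)^q$. For $0\le i<r$, join $z\in L_i$ to $z'\in L_{i+1}$ if they agree outside block $i$ and $(z'_i,z_{\ge i})$ is a clique. These edges form the \emph{left gap} $i$. The same rule defines the \emph{right gap} $i$, between $z\in L'_i$ and $z'\in L'_{i+1}$. The graph has $n=O(N^q)$ vertices and can be built in $O(N^{2q})$ time. Call a pair $s\in L_0$, $t\in L'_0$ \emph{good} if $(s,t)$ is a clique.

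\begin{lemma}\label{lem:gap}
If $H$ has a clique of size $2q+1$, then some good pair is at distance $2r$. Otherwise every good pair is at distance at least $4r$.
\end{lemma}

\begin{proof}
Write a clique of size $2q+1$ as $(s,t,u)$, where $u$ is a single vertex. The sequence $x_i=(u,s_{<i},t_{<i})$ has exactly $3^i$ entries. Both $(x_i,s_{\ge i})$ and $(x_i,t_{\ge i})$ are cliques. Starting from $s$, replace block $i$ by $x_i$, for $i=0,\dots,r-1$ in turn. This is a path of length $r$ from $s$ to $(x_0,\dots,x_{r-1})\in L_r$. The same vertex is reached from $t$ in $r$ steps.

For the converse, take a good pair $s,t$ joined by a path of length less than $4r$. The path crosses each gap an odd number of times. So for some $i$, it crosses both the left gap $i$ and the right gap $i$ exactly once.

Before the left crossing, the path changes only blocks of index less than $i$. Hence this crossing writes into block $i$ a sequence $x$ such that $(x,s_{\ge i})$ is a clique. Between the two crossings, the path changes only blocks of index greater than $i$. So block $i$ still equals $x$ when the right crossing begins. After that crossing, only blocks of index less than $i$ change. Hence $(x,t_{\ge i})$ is a clique too.

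Since the pair is good, $(x,s_{\ge i},t_{\ge i})$ is a clique. Its size is $3^i+2\bigl(q-(3^i-1)/2\bigr)=2q+1$.
\end{proof}

If $2r\alpha+\beta<4r$, then $H$ has the clique if and only if some good pair has an $(\alpha,\beta)$-approximate estimate below $4r$. An algorithm with running time $O(n^{2+1/q-\eta})$ would therefore detect the clique in $O(N^{2q}+N^{2q+1-q\eta})$ time. This contradicts the hypothesis.

For the last claim of Theorem~\ref{thm:lower}, let $\alpha\le3/2$ and take $r=\lfloor\beta\rfloor+1$. Then $2r\alpha+\beta<4r$. Time $\TO(n^{2+1/k})$ is possible only if $1/k\ge2/(3^r-1)$. This gives $\beta+1\ge r\ge\log_3(2k+1)$. \qed

\medskip
The bound also holds for decremental algorithms with constant query time, since we can query all pairs before the first update.

\appendix

\section{Proof of Lemma~\ref{lem:scale}}

Round each weight up to a power of $1+\eps$, and ignore updates that leave the rounded weight unchanged. Each edge is now updated $O(\log n)$ times. For each power of two $\tau$ between $1$ and a sufficiently large polynomial in $n$, let $G_\tau$ consist of the edges of rounded weight at most $\tau$, with the rounded weights divided by $\tau$. Each $G_\tau$ is decremental and satisfies Assumption~\ref{ass:unit}.

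Run the given algorithm on every $G_\tau$, and call its estimates $\est^\tau$. For each pair, store $\min_\tau\tau\cdot\est^\tau(s,t)$, and recompute it when one of its terms changes. This takes $\TO(T)$ expected time in total. The stored value is never below $|st|$.

Now let $s\ne t$ be connected, and take a shortest $st$ path whose heaviest edge has weight $W_{st}$. Let $x\le(1+\eps)|st|$ be its rounded length. Let $\tau$ be the least power of two with $\tau\ge\max\{2W_{st},\eps x/\beta\}$. The path lies in $G_\tau$ and has length at most $\beta/\eps$ there. Since $(1+2\eps)\beta/\eps+\beta\le\Lambda$, the guarantee applies to the pair in $G_\tau$. Also $\beta\tau\le4\beta W_{st}+2\eps x$. So the stored value is at most
\[
(1+2\eps)x+\beta\tau\ \le\ (1+4\eps)x+4\beta W_{st}\ \le\ (1+7\eps)|st|+4\beta W_{st}.
\]

\section{Proof of Lemma~\ref{lem:sample}}

We have $\ell\ge1$ because $n/Q>1$. For $j<\ell$, both $\log(Qd_j)$ and $\log(n/d_j)$ lie in $[\log Q,\,k\log Q]$. The first increases with $j$ and the second decreases. A step with $d_{j+1}=Qd_j^2$ doubles the first, and a step with $d_{j+1}=\sqrt{nd_j}$ halves the second. Each kind of step therefore occurs at most $\log k+1$ times.

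The bound on $|A_j|$ follows from the Chernoff bound. The claim about balls is trivial for $j=0$ and $j=\ell+1$. For any other $j$, fix a version of the graph and a vertex $v$. There are at most $n$ distinct balls around $v$. A ball with more than $Cd_j\ln n$ vertices avoids $A_j$ with probability at most $n^{-C}$. The graph has $O(n^2\log n)$ versions, and they do not depend on the sampling. A union bound, with $C$ a large enough constant, completes the proof.

\section{Proof of Lemma~\ref{lem:stars}}

Distances in $G[B_\sigma]$ are at least distances in $G$, so $\delta_\sigma(y)\ge|cy|$. Balls only shrink over time, so the current $\ball(c,\rho)$ is contained in $B_\sigma$. If $|cy|\le\rho$, then every shortest $cy$ path lies in this ball. Hence $\delta_\sigma(y)\le(1+\eps)|cy|$.

When a $j$-star is created, \eqref{eq:p} gives $|cA_{j+1}|>\rho$. So $|B_\sigma|=\TO(d_{j+1})$ by Lemma~\ref{lem:sample}. By \eqref{eq:rates}, the $j$-stars have total size $\TO(nd_{j+1}/d_j)=\TO(Qnd_j)$.

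We keep the adjacency lists of $G$ sorted by weight. To find $B_\sigma$, we run Dijkstra's algorithm from $c$, and stop scanning a list at the first edge that gives a length above $\rho$. Every other scanned edge has both ends in $B_\sigma$, so this takes $\TO(|B_\sigma|^2)$ time. We then read $G[B_\sigma]$ from the adjacency matrix. With each edge we record the stars that contain it, so that its updates reach only those stars.

By Theorem~\ref{thm:sssp} and Assumption~\ref{ass:unit}, a star costs $\TO(|B_\sigma|^2)$ time in total. By \eqref{eq:rates}, the $j$-stars together cost $\TO(nd_{j+1}^2/d_j)=\TO(Qn^2)$.

\section{Proof of Lemma~\ref{lem:labels}}

A new node starts with label $0$. After applying a batch, repeat the following while possible. Choose a non-root $x$ with a finite label and no tight arc, and raise $\lambda(x)$ by $\mu$. If the result exceeds $\Lambda$, set it to $\infty$.

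Each node $x$ keeps the values $\lambda(y)+w$ of its incoming arcs in a heap. We examine $x$ only when it is added, or when its heap or label changes. A node is raised $O(\Lambda/\mu)=\TO(1)$ times, and each raise changes one heap entry per outgoing arc. This gives the time bound.

When the process stops, each non-root with a finite label has a tight arc. Follow tight arcs backwards from $x$. The labels strictly decrease, so we reach a root along a path of weight at most $\lambda(x)$. Each arc weighs at least the distance between the positions of its ends. The triangle inequality now gives \ref{L1}.

For \ref{L2}, extend $\Phi$ to the relays in topological order. For a relay $x$, let $\Phi(x)$ be the minimum of $\Phi(y)+w$ over its incoming arcs $y\to x$, or $\infty$ if it has none. A relay gains no incoming arcs, and weights never decrease. So the extended $\Phi$ never decreases either. After every batch, each non-root $x$ with $\Phi(x)\le\Lambda$ has an incoming arc $y\to x$ with $\Phi(y)+w\le\Phi(x)$. For a relay this holds by definition. For any other node, take the last arc of a supporting route.

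We claim that, at all times, $\lambda(x)\le\Phi(x)$ for every $x$ with $\Phi(x)\le\Lambda$. Applying a batch preserves this, since $\Phi$ does not decrease and new labels are $0$. Suppose that we are about to raise such a node $x$, and take the arc $y\to x$ found above. Since $\Phi(y)\le\Lambda$, the claim holds for $y$. The arc is not tight, and all labels and weights are multiples of $\mu$. Therefore
\[
\lambda(x)+\mu\ \le\ \lambda(y)+w\ \le\ \Phi(y)+w\ \le\ \Phi(x)\ \le\ \Lambda.
\]
So the claim still holds after the raise.

\end{document}
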